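\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
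\newcommand{\cone}{\mathcal{C}}
\newcommand{\fam}{\mathcal{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\so}{\mathfrak{so}}

\begin{document}

\title{Finite generation of cones of special subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An orthogonal Shimura variety of dimension $n$ contains infinitely many special subvarieties of each codimension $g$, and their classes span a convex cone. Using unipotent dynamics and the modularity of special cycles we show that in cohomology finitely many of them generate this cone, in every codimension, at every level and over every totally real field. Over $\Q$ the same holds in the Chow group when $n\geq 4g-1$. We also prove two conjectures of Zuffetti on the polyhedrality of cones in codimension two.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the convex cone spanned by the special subvarieties of a given codimension in an orthogonal Shimura variety.

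Let $F$ be a totally real field and let $(V,Q)$ be a quadratic space over $F$ which has signature $(n,2)$ at one real place and is positive definite at the others. Write $V_\R$ for the completion at the distinguished place and $D$ for the Hermitian symmetric domain of negative planes in $V_\R$. A congruence subgroup $\Gamma<\Orth(V)$ acting holomorphically on $D$ defines a quasi-projective variety
\[
X=\Gamma\backslash D
\]
of dimension $n$. We denote by $\omega$ its Hodge class, the first Chern class of the bundle of modular forms of weight one.

A totally positive definite subspace $U\subset V$ of dimension $g$ determines the subdomain $D_U=\{z\in D: z\perp U\}$. Its image in $X$ is an irreducible subvariety of codimension $g$. We reserve the name \emph{special subvariety} for these images; they are the irreducible components of Kudla's special cycles \cite{Kud97}. Let $A^g(X)$ be either $H^{2g}(X,\R)$ or $\CH^g(X)\otimes\R$, and let
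\[
\cone^g(X)\subset A^g(X)
\]
be the set of finite non-negative combinations of classes of special subvarieties of codimension $g$.

\begin{Ques}\label{q:main}
Is $\cone^g(X)$ generated by finitely many special subvarieties, and hence a closed rational polyhedral cone?
\end{Ques}

\begin{remark}
For Noether--Lefschetz divisors on the moduli space of polarized K3 surfaces the question was raised by Peterson \cite{Pet15} and answered affirmatively by Bruinier and M\"oller \cite{BM19}. Their theorem covers $g=1$ and $F=\Q$ when $n\geq3$ and $\Gamma$ is the discriminant kernel of a lattice that splits two hyperbolic planes. Generators of these cones are computed by Barros, Beri, Flapan and Williams \cite{BBFW}.
\end{remark}

\begin{remark}
Higher codimension was taken up by Zuffetti \cite{Zuf22,Zuf24}. He showed that the generating rays can accumulate at infinitely many rays, which are spanned by products of powers of $\omega$ with larger special subvarieties. For unimodular lattices and $g=2$ he proved that the accumulation rays span a polyhedral cone. Finite generation of the cone itself remained open; see Conjecture~\ref{conj:Z} below.
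\end{remark}

We answer Question~\ref{q:main} completely in cohomology.

\begin{Thm}[Finite generation in cohomology]\label{thm:coh}
For all $F$, $V$, $\Gamma$ as above and all $1\leq g\leq n$, the cone $\cone^g(X)\subset H^{2g}(X,\R)$ is generated by finitely many special subvarieties. If $g<n$, then $\omega^g$ lies in its relative interior.
\end{Thm}

\begin{remark}[Accumulation rays]
The criterion of Bruinier and M\"oller is that a cone is finitely generated if its generators converge projectively to an interior point. For $g\geq 2$ there are many limit points, and nothing forces them into the interior. We therefore apply the criterion only to $\omega^g$. The theorem of Mozes and Shah \cite{MS95} shows that the subvarieties whose rays stay away from $\omega^g$ lie in finitely many special divisors. Each of these is again an orthogonal Shimura variety, and we continue with its own cone. Such a descent goes back to Clozel and Ullmo \cite{CU05}.
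\end{remark}

\begin{remark}[Positivity]
In \cite{BM19} the interior point comes from a weakly holomorphic modular form with non-negative coefficients. We argue dually. A linear form supporting the cone at $\omega^g$ produces a Siegel modular form, and an induction on $g$ shows that its singular Fourier coefficients vanish. What remains has non-negative coefficients and no constant term at any cusp. It is zero for the classical reason that makes the coefficients of a cusp form change sign.
\end{remark}

\subsection{A strengthening}
Over $\Q$ and in small codimension, the result holds for rational equivalence.

\begin{Thm}[Finite generation in the Chow group]\label{thm:chow}
Let $F=\Q$, $g\geq1$ and $n\geq 4g-1$. Then $\cone^g(X)\subset\CH^g(X)\otimes\R$ is generated by finitely many special subvarieties, and $\omega^g$ lies in its relative interior.
\end{Thm}

For $g=1$ this removes the hypotheses on the lattice and on the level from the theorem of Bruinier and M\"oller quoted above. Taking $n=19$ in the two theorems gives the following.

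\begin{Cor}
On the moduli space of quasi-polarized K3 surfaces of any degree, the irreducible components of the locus of Picard rank at least $g+1$ span a rational polyhedral cone in $H^{2g}$ for every $g$, and in $\CH^g\otimes\R$ for $g\leq 5$.
\end{Cor}

Let now $L\subset V$ be an even unimodular lattice of signature $(n,2)$ with $n>2$, and let $\Gamma$ preserve $L$. For a positive definite half-integral $2\times 2$ matrix $T$, the special cycle $Z(T)$ is the sum of the special subvarieties attached to the pairs of vectors in $L$ with moment matrix $T$. These cycles are reducible in general, so they span a subcone of $\cone^2(X)$, and its polyhedrality is a separate problem. Let $M_k$ be the space of Siegel modular forms of weight $k$ for $\Sp_4(\Z)$ with real Fourier coefficients, and let $c_T\in M_k^*$ extract the coefficient of index $T$.

\begin{Conj}[{Zuffetti \cite[Conjectures 1 and 2]{Zuf22}}]\label{conj:Z}
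\leavevmode
\begin{enumerate}
\item The cycles $Z(T)$ with $T>0$ span a polyhedral cone in $\CH^2(X)\otimes\Q$.
\item If $k>4$ and $k\equiv2 \bmod 4$, the functionals $c_T$ with $T>0$ span a polyhedral cone in $M_k^*$.
\end{enumerate}
\end{Conj}

Zuffetti verified both statements by computer for $k\leq 38$ and $n\leq74$.

\begin{Thm}[Fourier coefficients in genus two]\label{thm:genus2}
For every even $k>4$, the cone spanned by the $c_T$ with $T>0$ is generated by finitely many of them. In particular, both parts of Conjecture~\ref{conj:Z} hold.
\end{Thm}

Thus, in each such weight, a fixed finite set of Fourier coefficients decides whether all coefficients of positive definite index are non-negative.

\subsection{Further refinements and questions}
We do not answer Question~\ref{q:main} in the Chow group when $n<4g-1$ or $F\neq\Q$. Over $\Q$, the restriction on $n$ comes from the range of convergence of Klingen Eisenstein series. We also leave open the analogue of Theorem~\ref{thm:genus2} for the reducible cycles $Z(T)$ with $g\geq3$. Finally, the proof of Theorem~\ref{thm:coh} gives no bound on the generators, and it would be interesting to have one.

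\subsection{Organization of the paper}
Part 1 shows that the normalized classes of a generic sequence of special subvarieties converge to a multiple of $\omega^g$.
\begin{itemize}
\item In \S\ref{sec:coh} we prove this in cohomology, by unipotent dynamics.
\item In \S\ref{sec:chow} we lift the result to the Chow group.
\end{itemize}
Part 2 deduces finite generation.
\begin{itemize}
\item In \S\ref{sec:pos} we show that $\omega^g$ is an interior point.
\item In \S\ref{sec:proof} we prove Theorems~\ref{thm:coh} and~\ref{thm:chow}.
\item In \S\ref{sec:genus2} we prove Theorem~\ref{thm:genus2}.
\end{itemize}
Appendix~\ref{sec:app} contains the estimate for Fourier coefficients used in \S\ref{sec:chow} and \S\ref{sec:genus2}.

\subsection{Notation}
We write $Q(x)=\frac12(x,x)$ and, except in \S\ref{sec:genus2} and the appendix, $k=1+\frac n2$. A subspace of $V$ is \emph{positive} if it is totally positive definite; the zero subspace is allowed. A tuple $x\in V^g$ has span $U_x$ and moment matrix $Q(x)=(\frac12(x_i,x_j))_{i,j}$. For a positive definite matrix $T$, we let $\min(T)$ be the least value of $v^tTv$ on non-zero integer vectors.

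\subsubsection{The level}
A subgroup of finite index in $\Gamma$ gives a finite cover $X'\to X$. Push-forward maps $\cone^g(X')$ onto $\cone^g(X)$ and maps $\omega^g$ to a positive multiple of $\omega^g$. So it suffices to prove Theorems~\ref{thm:coh} and~\ref{thm:chow} for $X'$. We may therefore assume that $\Gamma=\Spin(V)(F)\cap K$ is neat, where $K=\prod_vK_v$ is a compact open subgroup of the finite adelic points of $\Spin(V)$. Then $X$ is smooth, and $\omega$ is represented by an invariant K\"ahler form, also denoted by $\omega$.

\subsubsection{Classes of special subvarieties}
For a positive subspace $U$ of dimension $r$, put $\Gamma_U=\Gamma\cap\Spin(U^\perp)$ and $X_U=\Gamma_U\backslash D_U$. This is a variety of the same kind as $X$. It comes with a finite morphism $\iota_U:X_U\to X$ satisfying $\iota_U^*\omega=\omega$. We set
\[
[U]=\iota_{U*}(1)\in A^r(X),\qquad \deg(U)=\int_{X_U}\omega^{n-r},\qquad \deg(X)=\int_X\omega^n .
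\]
The class $[U]$ is a positive multiple of the class of the image of $D_U$. If $U'\subset U^\perp$ is positive, then
\begin{equation}\label{eq:push}
\iota_{U*}[U']=[U\oplus U'].
\end{equation}

A sequence of positive subspaces $U_i$ is \emph{generic} if, for each positive line, only finitely many $U_i$ contain a $\Gamma$-translate of that line. Generic sequences of lines exist. Indeed, the divisors in $D$ attached to one $\Gamma$-orbit of lines form a locally finite family, whereas those attached to all positive lines are dense. Hence there are infinitely many orbits.

\subsubsection{Generating series}
Let $\mathcal S_g$ be the space of $\Gamma$-invariant functions on $V^g$ that are supported on a lattice and periodic under a lattice. For $\varphi\in\mathcal S_g$ put
\[
Z(T,\varphi)=\sum_{x}\varphi(x)\,(-\omega)^{g-\dim U_x}\,[U_x],
\]
where $x$ runs over the finitely many $\Gamma$-orbits in the support of $\varphi$ with $Q(x)=T$ and $U_x$ positive. In particular $Z(0,\varphi)=\varphi(0)(-\omega)^g$.

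\begin{Thm}[Modularity]\label{thm:mod}
Let $1\le g\le n$, and let $A^g(X)$ be the cohomology group or, if $F=\Q$, the Chow group. For every $\varphi\in\mathcal S_g$ and every linear form $\ell$ on $A^g(X)$, the series
\[
\theta_{\ell,\varphi}(\tau)=\sum_{T\geq0}\ell(Z(T,\varphi))\,q^T
\]
is a holomorphic Hilbert--Siegel modular form of genus $g$ and parallel weight $k$, whose level depends only on $\varphi$. For $\gamma$ in the metaplectic cover of $\Sp_{2g}(\mathcal O_F)$ one has $\theta_{\ell,\varphi}|\gamma=\theta_{\ell,\varphi'}$, where $\varphi'\in\mathcal S_g$ is obtained from $\varphi$ through the Weil representation.
\end{Thm}

In cohomology this is due to Kudla and Millson \cite{KM90}; see also \cite{Kud97}. In the Chow group it is due to Borcherds \cite{Bor99}, Zhang \cite{Zha09}, and Bruinier and Westerholt-Raum \cite{BR15}. We record the following consequence:
\begin{equation}\label{eq:const}
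\text{if $\ell(\omega^g)=0$, then the constant term of every $\theta_{\ell,\varphi}|\gamma$ vanishes.}
\end{equation}

\part{Limits of special subvarieties}

\section{The limit theorem in cohomology}\label{sec:coh}

The goal of this section is the following theorem.

\begin{Thm}\label{thm:limcoh}
Let $1\leq g\leq n-1$ and let $(U_i)$ be a generic sequence of positive subspaces of dimension $g$. Then
\begin{equation}\label{eq:limit}
\frac{[U_i]}{\deg(U_i)}\longrightarrow\frac{\omega^g}{\deg(X)}
\end{equation}
in $H^{2g}(X,\R)$.
\end{Thm}

For $F=\Q$ and $n-g\geq3$ this is contained in \cite[\S3]{Zuf24}, which builds on \cite{CU05,KoMa,TT23}; see also \cite{MT15}. We give a direct proof, since the induction in Part 2 also passes through curves, surfaces and other base fields.

Let $G=\Spin(V_\R)$, a connected Lie group in which $\Gamma$ is a lattice. Fix a point $z_0\in D$ and a positive definite subspace $U_0\subset V_\R$ of dimension $g$ orthogonal to $z_0$. Put $W=U_0^\perp$ and $H=\Spin(W)$, with Lie algebra $\h$. Since $W$ has signature $(n-g,2)$ with $n-g\geq1$, the group $H$ is connected and semisimple without compact factors, and $W$ is an absolutely irreducible $H$-module.

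Choose $b_i\in G$ with $b_iU_0=U_{i,\R}$. The orbit $\Gamma b_iH\subset\Gamma\backslash G$ is closed and carries an $H$-invariant probability measure $\nu_i$. Fix a unipotent one-parameter subgroup $u(t)$ of $H$ that lies in no proper normal subgroup. By the Mautner phenomenon, each $\nu_i$ is ergodic under $u(t)$.

\subsection{Intermediate groups}
We need to know that a proper intermediate algebra singles out some positive vectors. For related descriptions of intermediate groups see \cite{EV08} and \cite[\S2]{AMW}.

\begin{Lem}\label{lem:inter}
Let $\m$ be a proper subalgebra of $\so(V_\R)$ containing $\h$. Then there is a non-zero subspace $U''\subset U_0$ which is annihilated by every nilpotent element of $\m$.
\end{Lem}

\begin{proof}
As an $H$-module,
\[
\so(V_\R)=\Lambda^2V_\R=\h\oplus(W\otimes U_0)\oplus\Lambda^2U_0 .
\]
The second summand is $W$-isotypic and the third is trivial. Since $\m\supset\h$, it follows that $\m=\h\oplus(W\otimes U')\oplus\mathfrak k$ with $U'\subset U_0$ and $\mathfrak k\subset\Lambda^2U_0$. Brackets of elements of $W\otimes U_0$ span a space containing $\Lambda^2U_0$, so $U'\neq U_0$. The inclusion $[\mathfrak k,W\otimes U']\subset\m$ shows that $\mathfrak k$ preserves $U'$. Hence $\m$ preserves $W\oplus U'$ and its orthogonal complement $U''$. As $U''$ is positive definite, a nilpotent element acts on it by zero.
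\end{proof}

\subsection{Equidistribution of the orbits}
We use two results on unipotent flows.

\begin{Thm}[{Mozes--Shah \cite[Theorem 1.1]{MS95}}]\label{thm:MS}
Suppose that $u(t)$-invariant ergodic probability measures $\nu_i$ on $\Gamma\backslash G$ converge to a probability measure $\nu$. Let $M$ be the stabilizer of $\nu$ in $G$ and let $x\in\supp\nu$. Then $\supp\nu=xM$. If $\varepsilon_i\to1$ in $G$ and the trajectory $x\varepsilon_iu(t)$ is equidistributed with respect to $\nu_i$, then $\supp\nu_i\subset xM\varepsilon_i$ for all large $i$.
\end{Thm}

\begin{Thm}[{Dani--Margulis \cite[Theorem 2]{DM91}}]\label{thm:DM}
Let $F=\Q$ and $\epsilon>0$. There is a compact set $C\subset\Gamma\backslash G$ such that for every $a\in G$ one of the following holds. Either $\Gamma au(t)$ lies in $C$ for a proportion at least $1-\epsilon$ of every long enough interval $[0,t_0]$, or $au(t)a^{-1}$ is contained in a proper parabolic subgroup defined over $\Q$.
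\end{Thm}

\begin{Prop}\label{prop:equi}
The measures $\nu_i$ converge to the $G$-invariant probability measure on $\Gamma\backslash G$.
\end{Prop}

\begin{proof}
We first exclude escape of mass. If $F\neq\Q$, then $\Gamma\backslash G$ is compact, so let $F=\Q$. An $H$-invariant subspace of $V_\R$ either contains $W$ or lies in $U_0$. Thus $H$ preserves no non-zero isotropic subspace and lies in no proper parabolic subgroup. The conjugates of $u(t)$ generate $H$. So, for each proper rational parabolic subgroup $P$, the elements $h\in H$ with $b_ihu(t)h^{-1}b_i^{-1}\subset P$ form a proper analytic subset of $H$. There are countably many $P$, so the first alternative of Theorem~\ref{thm:DM} holds for $a=b_ih$ and almost every $h$. By the ergodic theorem, $\nu_i(C)\geq1-\epsilon$ for all $i$.

Now let $\nu$ be the limit of a subsequence. It is an $H$-invariant probability measure. Take $M$, $x=\Gamma a$ and $\varepsilon_i$ as in Theorem~\ref{thm:MS}, and let $\m\supset\h$ be the Lie algebra of $M$. Since $x\varepsilon_i\in\Gamma b_iH$, there are $\gamma_i\in\Gamma$ with
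\[
a\varepsilon_iU_0=\gamma_iU_{i,\R}.
\]
The inclusion $x\varepsilon_iH\subset xM\varepsilon_i$ gives $\Ad(\varepsilon_i)\h\subset\m$ for $i\geq i_0$.

Suppose that $M\neq G$, and let $U''$ be as in Lemma~\ref{lem:inter}. The algebra $\Ad(\varepsilon_i)\h$ is spanned by nilpotent elements, and the vectors it annihilates are exactly those of $\varepsilon_iU_0$. Hence $aU''\subset\gamma_iU_{i,\R}$ for all $i\geq i_0$. Intersections of subspaces commute with extension of scalars, so $\bigcap_{i\geq i_0}\gamma_iU_i$ contains a line defined over $F$. This contradicts genericity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limcoh}}
Put $p=n-g$. By Poincar\'e duality it suffices to test \eqref{eq:limit} against a compactly supported $2p$-form $\eta$ on $X$. Let $\xi\in\Lambda^{2p}T_{z_0}D$ be the multivector tangent to $D_{U_0}$ with $\omega^p(\xi)=1$. The function $f(\Gamma a)=\eta(a_*\xi)$ is continuous with compact support, and
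\[
\frac{1}{\deg(U_i)}\int_{X_{U_i}}\iota_{U_i}^*\eta=\int f\,d\nu_i .
\]
By Proposition~\ref{prop:equi} this tends to the mean of $f$ over $\Gamma\backslash G$. In that mean we may replace $\xi$ by its average $\bar\xi$ over the stabilizer of $z_0$.

The stabilizer acts on $T_{z_0}D\cong\C^n$ through $\SO(n)\times\mathrm U(1)$, and $T_{z_0}D_{U_0}$ corresponds to $\C^p$. Since $p<n$, some reflection in $\Orth(n)$ fixes $\xi$. So $\bar\xi$ is an $\Orth(n)$-invariant multivector of type $(p,p)$. Such multivectors form a line, because $\Lambda^p\C^n$ is irreducible under $\Orth(n)$. The multivector $\xi'$ defined by $\eta(\xi')\,\omega^n=\eta\wedge\omega^g$ for all $\eta$ lies on this line, and $\omega^p(\xi')=\omega^p(\bar\xi)=1$. Therefore $\bar\xi=\xi'$, and the mean of $f$ is $\deg(X)^{-1}\int_X\eta\wedge\omega^g$.
\qed

\section{The limit theorem in the Chow group}\label{sec:chow}

In this section $F=\Q$, $g\geq 1$ and $n\geq4g-1$, so that $k>2g$.

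\begin{Thm}\label{thm:limchow}
The classes $[U]$ with $\dim U=g$ span a finite-dimensional subspace of $\CH^g(X)\otimes\R$, and \eqref{eq:limit} holds in the Chow group for every generic sequence.
\end{Thm}

We first express each $[U]$ through the Fourier coefficients of a fixed finite set of generating series. We then compare the size of these coefficients with $\deg(U)$.

\subsection{Orbits of primitive tuples}
Fix an even lattice $L\subset V$ stable under $K$. A tuple $x\in L^g$ is \emph{primitive at $p$} if its entries are linearly independent modulo $p$, and \emph{primitive} if this holds for all $p$. Call a prime $p$ \emph{good} if it is odd, $L_p$ is self-dual and $K_p$ is the full stabilizer of $L_p$. All but finitely many primes are good.

\begin{Lem}\label{lem:orbits}
There is an integer $N$, divisible exactly by the primes that are not good, with the following property. Let $x,x'\in L_p^g$ be primitive at $p$, with $Q(x)=Q(x')$ and $x\equiv x' \bmod NL_p$. Then $x'\in K_px$.

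Moreover, if $x,x'\in L^g$ are primitive, $Q(x)=Q(x')>0$ and $x\equiv x'\bmod NL$, then $x'\in\Gamma x$.
\end{Lem}

\begin{proof}
Let $p$ be good. By Witt's theorem over $\Z_p$ (see \cite[\S4]{Kne02}), the tuples are equivalent under $\Orth(L_p)$. The orthogonal complement of $x$ in $L_p$ contains a self-dual lattice of rank $n+2-2g\geq2$. This lattice represents all units, so its reflections can be used to make the determinant and the spinor norm trivial. Hence $x'\in K_px$.

For any $p$, let $P\subset L_p^g$ be the compact open set of tuples primitive at $p$. The map $Q$ is a submersion on $P$, so
\[
\Omega=\{(x,x')\in P\times P:Q(x)=Q(x')\}
\]
is a compact $p$-adic manifold. Every tangent vector to the fiber of $Q$ at $x$ has the form $Yx$ with $Y\in\so(V_p)$. So the map $K_p\times P\to\Omega$, $(h,x)\mapsto(x,hx)$, is a submersion. Its image is an open neighborhood of the diagonal, and therefore contains all pairs in $\Omega$ that are congruent modulo some fixed power of $p$. This defines $N$.

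In the global situation we obtain $x'=\kappa x$ with $\kappa\in K$. Put $\mathbf H=\Spin(U_x^\perp)$. The space $U_x^\perp$ is indefinite of dimension at least $3$, so its rotations have all rational spinor norms. Together with Witt's theorem, this gives $x'=\gamma x$ for some $\gamma\in\Spin(V)(\Q)$. Then $\gamma^{-1}\kappa\in\mathbf H(\A_f)$. By strong approximation \cite[Theorem 7.12]{PR94} there is $h\in\mathbf H(\Q)\cap\gamma^{-1}K$. The element $\gamma h$ lies in $\Gamma$ and maps $x$ to $x'$.
\end{proof}

Let $U$ be positive of dimension $g$, let $x$ be a basis of $U\cap L$, and put $T=Q(x)$. Let $\varphi$ be the indicator function of $\Gamma x+NL^g$. Tuples in its support are primitive at the primes dividing $N$. By Lemma~\ref{lem:orbits}, the orbit $\Gamma x$ consists of the $y$ with $\varphi(y)=1$ and $Q(y)=T$ that are primitive at all good primes.

We detect this last condition by M\"obius inversion over the lattices between the $\Z$-span of $y$ and $U_y\cap L$. Let $A$ run over representatives, modulo $\GL_g(\Z)$ on the left, of the integral $g\times g$ matrices with non-zero determinant prime to $N$. Let $\mu(A)$ be the M\"obius function of the lattice of subgroups of $\Z^g/A\Z^g$. It is multiplicative over primes, equals $(-1)^ap^{a(a-1)/2}$ for $(\Z/p\Z)^a$, and vanishes for all other $p$-groups. Substituting $y=y'A$, we obtain the finite sum
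\begin{equation}\label{eq:mob}
[U]=\sum_A\mu(A)\,Z(T_A,\varphi_A),
\end{equation}
where $T_A=(A^{-1})^tTA^{-1}$ and $\varphi_A(y')=1_{L^g}(y')\varphi(y'A)$. Each $\varphi_A$ is the indicator function of a $\Gamma$-invariant subset of $(L/NL)^g$. These functions therefore lie in a finite set $\Phi\subset\mathcal S_g$ independent of $U$. By the $q$-binomial theorem,
\begin{equation}\label{eq:mobconv}
\sum_A|\mu(A)|\,|\det A|^{-s}\leq\prod_p\prod_{j=0}^{g-1}(1+p^{j-s})<\infty\qquad\text{for }s>g.
\end{equation}

\subsection{The degree}

\begin{Lem}\label{lem:deg}
With $U$ and $T$ as above, $\deg(U)\gg\det(T)^{k-(g+1)/2}$ uniformly in $U$.
\end{Lem}

\begin{proof}
Let $\lambda_T$ be the Gelfand--Leray form $dy/dQ(y)$ on the variety $\{y\in V^g:Q(y)=T\}$, where $dy$ is normalized by $L^g$. Let $\alpha_p$ be the $\lambda_T$-volume of $K_px$. Siegel's formula reads
\begin{equation}\label{eq:siegel}
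\deg(U)=c\,\det(T)^{k-(g+1)/2}\prod_p\alpha_p
\end{equation}
with $c>0$ independent of $U$. To see this, fix a gauge form on $\Spin(V)$ and give $\mathbf H=\Spin(U^\perp)$ its quotient by $\lambda_T$. Both groups have Tamagawa number one \cite{Wei82} and satisfy strong approximation. Hence
\[
\vol(\Gamma_U\backslash\mathbf H(\R))=\vol(\Gamma\backslash G)\prod_p\frac{\vol(K_p)}{\vol(K_p\cap\mathbf H(\Q_p))}=\vol(\Gamma\backslash G)\prod_p\alpha_p .
\]
Over $\R$, the form $\lambda_T$ is $\det(T)^{(2k-g-1)/2}$ times the transport of the form attached to the identity matrix. This gives \eqref{eq:siegel}.

If $p\mid N$, then $K_px$ contains all $y\equiv x\bmod NL_p$ with $Q(y)=Q(x)$. The volume of this set is a positive continuous function of $x$ on the compact set $P$, so $\alpha_p\gg1$.

If $p$ is good, Lemma~\ref{lem:orbits} and Hensel's lemma give
\[
\alpha_p=p^{g(g+1)/2-2kg}\,\#\{y\in(L/pL)^g\text{ independent}:Q(y)\equiv T\},
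\]
and the set on the right is non-empty. We count it one entry at a time. The $j$-th entry satisfies a quadratic equation on an affine space of dimension $2k-j+1$, whose quadratic part has rank at least $2k-2j+2$. By Gauss sums there are $p^{2k-j}(1+O(p^{j-k}))$ solutions, and at most $p^{j-1}$ of them depend on the earlier entries. Thus $\alpha_p=1+O(p^{g-k})$. As $k-g>1$, the product of all $\alpha_p$ is bounded below.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limchow}}
For $\varphi\in\Phi$, the forms $\theta_{\ell,\varphi}$ lie in a finite-dimensional space independent of $\ell$. So the classes $Z(T,\varphi)$ span a finite-dimensional space, and \eqref{eq:mob} proves the first assertion.

Let $(U_i)$ be generic, with matrices $T_i$. The vectors of $L$ with a given positive value of $Q$ form finitely many $\Gamma$-orbits, so $\min(T_i)\to\infty$. We test \eqref{eq:limit} against a linear form $\ell$.

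Suppose first that $\ell(\omega^g)=0$. By \eqref{eq:const}, Proposition~\ref{prop:fourier} applies to the finitely many forms $\theta_{\ell,\varphi}$ with $\varphi\in\Phi$. In a non-zero term of \eqref{eq:mob} we have $\min(T_A)\geq\max\{1,\min(T)/\det(A)^2\}$. With Lemma~\ref{lem:deg} this yields, for some $\delta>0$,
\[
\frac{|\ell([U_i])|}{\deg(U_i)}\ll\sum_A\frac{|\mu(A)|}{|\det A|^{2k-g-1}}\,\max\Big\{1,\frac{\min(T_i)}{\det(A)^2}\Big\}^{-\delta}.
\]
Since $2k-g-1>g$, the right-hand side tends to $0$ by \eqref{eq:mobconv} and dominated convergence.

The boundary of the Baily--Borel compactification of $X$ has dimension at most one, $\omega$ extends to an ample class, and $g\leq n-2$. So $X$ contains a compact subvariety of dimension $g$, on which $\omega^g$ has positive degree. Hence there is a linear form $\ell_1$ that factors through cohomology and has $\ell_1(\omega^g)=1$. For $\ell_1$ the convergence is Theorem~\ref{thm:limcoh}. An arbitrary $\ell$ is the sum of $\ell(\omega^g)\ell_1$ and a form vanishing at $\omega^g$.
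\qed

\part{From limits to finite generation}

\section{Positivity}\label{sec:pos}

We treat cohomology and Chow groups together. Call the pair $(X,g)$ \emph{admissible} in the following cases:
\begin{itemize}
\item $A^\bullet$ is cohomology and $0\leq g\leq n-1$;
\item $A^\bullet$ is the Chow group, $F=\Q$, $g\geq0$ and $n\geq4g-1$.
\end{itemize}
For an admissible pair with $g\geq1$, Part 1 shows that $\cone^g(X)$ spans a finite-dimensional space and that \eqref{eq:limit} holds for generic sequences. Moreover, the following pairs are then admissible too: $(X,g-1)$; $(X_U,g-1)$ for a positive line $U$; and $(X_U,1)$ for a positive subspace $U$ of dimension $g-1$.

We begin with two elementary lemmas.

\begin{Lem}\label{lem:convex}
Let $\fam$ be a subset of a finite-dimensional real vector space and let $v$ be a vector. Suppose that every linear form which is $\geq0$ on $\fam$ and $\leq0$ at $v$ vanishes on $\fam\cup\{v\}$. Then some finite subset of $\fam$ generates a cone which is a neighborhood of $v$ in the span of $\fam\cup\{v\}$.
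\end{Lem}

\begin{proof}
By the separation theorem, $v$ is an interior point, within this span, of the cone generated by $\fam$. Choose a simplex around $v$ inside the cone. Each of its vertices is a non-negative combination of finitely many elements of $\fam$.
\end{proof}

\begin{Lem}\label{lem:sign}
Let $f$ be a holomorphic Hilbert--Siegel modular form of parallel integral or half-integral weight $k$, and let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. If all Fourier coefficients of $f$ are non-negative and the constant term of $f|S$ vanishes, then $f=0$.
\end{Lem}

\begin{proof}
Evaluate $f$ at the point $\tau_y$ that equals $iy\cdot1_g$ at every real place. Then $f(\tau_y)$ is non-negative and does not decrease as $y\downarrow0$. On the other hand,
\[
|f(\tau_y)|=y^{-kg[F:\Q]}\,\big|(f|S)(\tau_{1/y})\big|,
\]
and the last factor decays exponentially in $1/y$. So $f(\tau_y)=0$ for all $y$, and every coefficient vanishes.
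\end{proof}

\begin{Prop}\label{prop:pos}
Let $(X,g)$ be admissible. Let $\ell$ be a linear form on $A^g(X)$ which is non-negative on $\cone^g(X)$ and satisfies $\ell(\omega^g)\leq0$. Then $\ell(\omega^{g-r}[U])=0$ for every positive subspace $U$ of any dimension $r\leq g$, including $U=0$.
\end{Prop}

\begin{proof}
We use induction on $g$. For $g=0$ the hypotheses say that $\ell(1)\geq0$ and $\ell(1)\leq0$.

Let $g\geq1$ and let $U$ be positive of dimension $g-1$. By \eqref{eq:push}, the form $\ell\circ\iota_{U*}$ is non-negative on $\cone^1(X_U)$. Applying \eqref{eq:limit} on $X_U$ to a generic sequence of lines, we get
\[
\ell(\omega\,[U])=\ell(\iota_{U*}\omega)\geq0 .
\]
Hence the form $\ell(\omega\,\cdot\,)$ on $A^{g-1}(X)$ satisfies the hypotheses of the proposition. By induction, the conclusion holds for all $r<g$. In particular $\ell(\omega^g)=0$.

Let $\varphi$ be the indicator function of $L^g$ for a $\Gamma$-stable lattice $L\subset V$. We have just shown that the coefficients of $\theta_{\ell,\varphi}$ of singular index vanish. The other coefficients are sums of the non-negative numbers $\ell([U_x])$. By \eqref{eq:const} and Lemma~\ref{lem:sign}, $\theta_{\ell,\varphi}=0$, so each of these numbers is zero. Every positive subspace of dimension $g$ has the form $U_x$ with $x\in L^g$, which finishes the proof.
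\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorems~\ref{thm:coh} and~\ref{thm:chow}]
For $g=n$ in Theorem~\ref{thm:coh} there is nothing to prove, since all points of $X$ have the same cohomology class. We show by induction on $g$ that $\cone^g(X)$ is finitely generated for all admissible pairs $(X,g)$ at once. The cone $\cone^0(X)$ has one generator, so let $g\geq1$.

Let $\mathcal E$ be the span of $\cone^g(X)$ and $\omega^g$. By Proposition~\ref{prop:pos} and Lemma~\ref{lem:convex}, finitely many classes $[U]$ generate a cone $\cone_0$ that is a neighborhood of $\omega^g$ in $\mathcal E$. This proves the assertions about $\omega^g$.

We claim that there are finitely many positive lines $R_1,\dots,R_s$ such that every $g$-dimensional positive subspace $U$ with $[U]\notin\cone_0$ contains a $\Gamma$-translate of one of them. Suppose not, and enumerate all positive lines. For each $i$ choose $U_i$ with $[U_i]\notin\cone_0$ that contains no translate of the first $i$ lines. This sequence is generic. By \eqref{eq:limit}, $[U_i]\in\cone_0$ for large $i$, a contradiction.

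If $U$ contains a translate of $R_j$, then $[U]\in\iota_{R_j*}\cone^{g-1}(X_{R_j})$ by \eqref{eq:push}. Therefore
\[
\cone^g(X)=\cone_0+\sum_{j=1}^s\iota_{R_j*}\,\cone^{g-1}(X_{R_j}).
\]
By induction and \eqref{eq:push}, each summand is generated by finitely many special subvarieties of $X$.
\end{proof}

\section{Fourier coefficients in genus two}\label{sec:genus2}

We now prove Theorem~\ref{thm:genus2}. Fix an even weight $k>4$ and put $\epsilon=(-1)^{k/2}$. We identify $T$ with the binary form $ax^2+rxy+my^2$, write $c(a,r,m)=c_T\in M_k^*$, and put $\Delta=4am-r^2$. The functional $c_T$ depends only on the $\GL_2(\Z)$-class of $T$.

The plan is the same as before. For each limit of the rays we find a subfamily of the $c_T$ whose cone contains that limit in its relative interior.

\subsection{Primitive Fourier--Jacobi coefficients}
We use the following facts from \cite[\S\S2, 5, 6]{EZ85}.
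\begin{itemize}
\item The Jacobi Eisenstein series $E_{k,m}$ has coefficients $e_m(a,r)$. When $\Delta=0$, the coefficient is $1$ if $2m\mid r$ and $0$ otherwise. When $\Delta>0$, it is a positive constant depending on $k$ and $m$ times $\epsilon\Delta^{k-3/2}\sum_{d\geq1}N_dd^{1-k}$, where $N_d$ counts the roots of $m\lambda^2+r\lambda+a$ modulo $d$. So $\epsilon\,e_m(a,r)\asymp_m\Delta^{k-3/2}$.
\item If a Jacobi cusp form of weight $k$ and index $m$ has coefficients $\gamma(a,r)$, then for each $r$ the series $\sum_a\gamma(a,r)q^{a-r^2/4m}$ is a cusp form of weight $k-\frac12$. In particular $\gamma(a,r)=O(\Delta^{k/2})$.
\item The Siegel Eisenstein series $E\in M_k$ has constant term $1$ and
\[
c(a,r,m)(E)=\frac{2}{\zeta(1-k)}\sum_{d\mid(a,r,m)}d^{k-1}e_1\Big(\frac{am}{d^2},\frac rd\Big).
\]
So $c_T(E)>0$ and $c_T(E)\asymp\Delta^{k-3/2}$ for $T>0$.
\end{itemize}

For $m\geq1$ put $\beta(m)=c(0,0,m)$ and $\beta^*(m)=\sum_{t^2\mid m}\mu(t)\beta(m/t^2)$. If $f\in M_k$ has Fourier--Jacobi coefficients $\phi_m$, define Jacobi forms of index $m$ by
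\[
\phi_m^*(\tau,z)=\sum_{t^2\mid m}\mu(t)\,\phi_{m/t^2}(\tau,tz).
\]
By M\"obius inversion,
\begin{equation}\label{eq:FJ}
\phi_m(\tau,z)=\sum_{t^2\mid m}\phi^*_{m/t^2}(\tau,tz),\qquad \beta(m)=\sum_{t^2\mid m}\beta^*(m/t^2).
\end{equation}

\begin{Lem}\label{lem:FJ}
The form $\phi_m^*-\beta^*(m)(f)\,E_{k,m}$ is a Jacobi cusp form.
\end{Lem}

\begin{proof}
If $\Delta=0$, then $ax^2+rxy+my^2=d(vx+wy)^2$ with $d,w\geq1$ and $(v,w)=1$, and $c(a,r,m)=\beta(d)$. Write a squarefree $t$ as $t_1t_2$ with $t_1\mid w$ and $(t_2,w)=1$. Then $t^2\mid m$ if and only if $t_2^2\mid d$. In that case $t\mid r$ and $c(a,r/t,m/t^2)=\beta(d/t_2^2)$. The coefficient of $\phi^*_m$ at $(a,r)$ is therefore
\[
\sum_{t_1\mid w}\mu(t_1)\sum_{t_2^2\mid d,\ (t_2,w)=1}\mu(t_2)\,\beta(d/t_2^2)(f).
\]
This vanishes unless $w=1$, that is, unless $2m\mid r$. If $w=1$, it equals $\beta^*(m)(f)$.
\end{proof}

For fixed $m$ and $r$, and $a\to\infty$, Lemma~\ref{lem:FJ} and \eqref{eq:FJ} give
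\begin{equation}\label{eq:asymp}
c(a,r,m)=\sum_{t^2\mid m,\ t\mid r}e_{m/t^2}(a,r/t)\,\beta^*(m/t^2)+O(\Delta^{k/2})
\end{equation}
in $M_k^*$. The error is $o(\Delta^{k-3/2})$. For $r=1$ only the term $t=1$ occurs. Hence, for $f\in M_k$,
\begin{equation}\label{eq:pure}
c(a,1,m)(f)\geq0\text{ for all }a\geq1\quad\Longrightarrow\quad\epsilon\beta^*(m)(f)\geq0 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:genus2}}
Suppose that the cone is not finitely generated. Enumerate the classes of positive definite $T$, and choose $T_i$ such that $c_{T_i}$ is outside the cone generated by the first $i$ classes. By reduction theory we may pass to a subsequence for which one of the two cases below holds.

In each case we find a family $\fam$ of functionals $c_T$ with $T>0$ that contains all $c_{T_i}$, and a limit $v$ of positive multiples of the $c_{T_i}$, such that Lemma~\ref{lem:convex} applies. Then all $c_{T_i}$ with $i$ large lie in the cone generated by a fixed finite subset of $\fam$. This contradicts the choice of the $T_i$.

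\textsc{Case 1: $\min(T_i)\to\infty$.}
Let $\fam$ consist of all $c_T$ with $T>0$, and let $v=c_0$ be the constant term. Proposition~\ref{prop:fourier}, applied to $f-c_0(f)E$ for each $f\in M_k$, shows that $c_{T_i}/c_{T_i}(E)\to c_0$.

Let $f\in M_k$ be non-negative on $\fam$ with $c_0(f)\leq0$. The limit gives $c_0(f)=0$. By \eqref{eq:pure} and \eqref{eq:FJ}, the elliptic cusp form $\epsilon\sum_{m\geq1}\beta(m)(f)q^m$ has non-negative coefficients. It vanishes by Lemma~\ref{lem:sign}. So all singular coefficients of $f$ vanish, and Lemma~\ref{lem:sign} gives $f=0$.

\textsc{Case 2: $T_i=(a_i,r,m)$ with $r,m$ fixed and $a_i\to\infty$.}
Put $\mathcal M=\{m/t^2:t^2\mid m,\ t\mid r\}$. By \eqref{eq:asymp}, along a subsequence
\[
\frac{c_{T_i}}{\Delta_i^{k-3/2}}\longrightarrow v=\sum_{m'\in\mathcal M}\lambda_{m'}\,\epsilon\beta^*(m')\qquad\text{with all }\lambda_{m'}>0 .
\]
Let $\fam$ consist of the functionals $c(a,r',m')$ of positive definite index for which either $(r',m')=(r,m)$, or $r'=1$ and $m'\in\mathcal M$.

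Let $f$ be non-negative on $\fam$ with $v(f)\leq0$. By \eqref{eq:pure}, each term of $v(f)$ is non-negative. So $\beta^*(m')(f)=0$ for all $m'\in\mathcal M$, and $v(f)=0$. By Lemma~\ref{lem:FJ}, $\phi^*_{m'}$ is a cusp form for all $m'\in\mathcal M$.

Now fix one of the pairs $(r',m')$ occurring in $\fam$. If $t^2\mid m'$ and $t\mid r'$, then $m'/t^2\in\mathcal M$. By \eqref{eq:FJ}, the series
\[
\sum_ac(a,r',m')(f)\,q^{a-r'^2/4m'}
\]
is a sum over these $t$ of cusp forms of weight $k-\frac12$, one coming from each $\phi^*_{m'/t^2}$. Its coefficients are non-negative, so it vanishes by Lemma~\ref{lem:sign}. Thus $f$ vanishes on $\fam$, and Lemma~\ref{lem:convex} applies.

This proves finite generation. It holds over $\Q$ as well, because $M_k$ has a basis with rational coefficients. This gives Conjecture~\ref{conj:Z}(2).

Finally, let $L$ be even unimodular of signature $(n,2)$ with $n>2$. Then $n\equiv2\bmod8$, so $k=1+\frac n2$ is even and at least $6$. The generating series of the $Z(T)$ is a Siegel modular form of weight $k$ and level one \cite{BR15}. Hence $c_T\mapsto Z(T)$ extends to a linear map $M_k^*\to\CH^2(X)\otimes\R$, as in \cite{Zuf22}. The image of a finitely generated cone is finitely generated, which proves Conjecture~\ref{conj:Z}(1).
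\qed

\appendix
\section{Fourier coefficients of forms without constant terms}\label{sec:app}

Estimates of the following kind were proved by Kitaoka, also by means of Klingen Eisenstein series; see \cite{Kit86}. We include a proof that covers half-integral weights, all levels and matrices $T$ of arbitrary shape.

\begin{Prop}\label{prop:fourier}
Let $k\in\frac12\Z$ with $k>2g$, and let $f$ be a Siegel modular form of genus $g$ and weight $k$ for a congruence subgroup of $\Mp_{2g}(\Z)$. Suppose that the constant term of $f|\gamma$ vanishes for every $\gamma\in\Mp_{2g}(\Z)$. Then there is $\delta>0$ such that
\[
c_T(f)\ll_f\det(T)^{k-(g+1)/2}\min(T)^{-\delta}\qquad\text{for all }T>0 .
\]
\end{Prop}

\subsection{Decomposition along the boundary}
The symplectic group acts on row vectors $(c,d)\in\R^g\times\R^g$ from the right. A point $\tau=x+iy$ of the Siegel upper half-space defines the positive definite form
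\[
P_\tau(c,d)=(cx+d)y^{-1}(cx+d)^t+cyc^t,
\]
and $P_{\gamma\tau}(w)=P_\tau(w\gamma)$. For a primitive isotropic sublattice $I\subset\Z^{2g}$, let $h_I(\tau)$ be the Gram determinant of $P_\tau$ on $I$. Throughout, $j$ is the rank of $I$ and $r=g-j$. The series
\begin{equation}\label{eq:klingen}
\sum_{\operatorname{rank}I=j}h_I(\tau)^{-k/2}
\end{equation}
converges locally uniformly for $k>g+r+1$ \cite[\S5]{Kli90}. This covers all $j\geq1$.

Let $I_j$ be spanned by the last $j$ basis vectors of $\Z^{2g}$. Then $h_{I_j}(\tau)=\det y_1/\det y$, where $\tau_1=x_1+iy_1$ is the upper left $r\times r$ block of $\tau$. Put
\[
f_{I_j}(\tau)=\lim_{t\to\infty}f\big(\tau+it\diag(0_r,1_j)\big),
\]
a function of $\tau_1$ alone. The operation $f\mapsto f_{I_j}$ commutes with the stabilizer of $I_j$. So for $I=I_j\gamma$ we may define $f_I=(f|\gamma^{-1})_{I_j}|\gamma$. This function is invariant under the real symplectic transvections along vectors of $I$. The hypothesis of the proposition says that $f_I=0$ for all $I$ of rank $g$.

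Suppose that $0\le j<g$ and that $f_I=0$ for all $I$ of rank $j+1$. Then the finitely many functions $(f|\gamma)_{I_j}$ are cusp forms of genus $r$. Hence
\begin{equation}\label{eq:seed}
\det(y)^{k/2}|f_I(\tau)|\ll h_I(\tau)^{-k/2}
\end{equation}
uniformly in $I$ of rank $j$. So $E_j=\sum_{\operatorname{rank}I=j}f_I$ is a modular form for the same group as $f$. For $j=0$ it is $f$ itself.

We claim that $(E_j)_I=f_I$ for all $I$ of rank $j$. It suffices to check this for $I=I_j$ and all translates of $f$. Take $\tau=\diag(\tau_1,it1_j)$. Expanding the Pl\"ucker vector of $I$ shows that $t^jh_I(\tau)$ is a polynomial in $t$ with non-negative coefficients, which is constant only for $I=I_j$. By \eqref{eq:seed} and dominated convergence, the terms with $I\neq I_j$ contribute nothing as $t\to\infty$. This proves the claim.

We may thus replace $f$ by $f-E_j$ and $j$ by $j-1$. Starting from $j=g-1$, we write the original form as $E_{g-1}+\dots+E_0$, where the terms of each $E_j$ satisfy \eqref{eq:seed}. It remains to estimate $c_T(E_j)$.

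\subsection{Proof of Proposition~\ref{prop:fourier}}
Group the terms of $E_j$ according to the lattice $I\cap(0\times\Z^g)$. Each group is periodic in $x$. If this lattice contains $(0,u)\neq0$, then the group is invariant under $x\mapsto x+su^tu$ for all real $s$. Its $T$-th Fourier coefficient then vanishes, because $uTu^t>0$. Call the remaining $I$ \emph{transversal}. Computing the Fourier coefficient at $y=T^{-1}$, we get
\begin{equation}\label{eq:integral}
c_T(E_j)\ll\det(T)^{k/2}\int_{\Sym_g(\R)/\Sym_g(\Z)}\ \sum_{I\text{ transversal}}h_I(x+iy)^{-k/2}\,dx .
\end{equation}

For a transversal $I$, the space $I\otimes\Q$ is the row space of a matrix $(C,B)$. Here $C\in\Z^{j\times g}$ is primitive and unique up to $\GL_j(\Z)$, and $B$ is a uniquely determined rational point of
\[
\mathcal B_C=\{B\in\R^{j\times g}:CB^t\text{ is symmetric}\}.
\]
If $d(B)$ is the index of $\{v\in\Z^j:vB\in\Z^g\}$ in $\Z^j$, then
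\[
h_I(x+iy)=d(B)^2\det\big((Cx+B)y^{-1}(Cx+B)^t+CyC^t\big).
\]
The map $x\mapsto Cx$ induces a surjection of $\Sym_g(\R)/\Sym_g(\Z)$ onto $\mathcal B_C/\mathcal B_C(\Z)$. Unfolding, the contribution of $C$ to the integral in \eqref{eq:integral} is
\begin{equation}\label{eq:unfold}
\sum_{B\in\mathcal B_C(\Q)/\mathcal B_C(\Z)}d(B)^{-k}\ \cdot\int_{\mathcal B_C}\det\big(By^{-1}B^t+CyC^t\big)^{-k/2}\,dB .
\end{equation}

After a unimodular change of variables we may assume that $C=(1_j,0)$. Write $y=aa^t$ with $a$ lower triangular, and let $a_1$ be the upper left $j\times j$ block of $a$, so that $CyC^t=a_1a_1^t$. The substitution $B=a_1wa^t$ preserves $\mathcal B_C$ and has Jacobian $|\det a_1|^{r+1}|\det a|^j$. It turns the matrix under the integral into $a_1(ww^t+1_j)a_1^t$. So \eqref{eq:unfold} equals
\[
\kappa\,\det(y)^{j/2}\det(CyC^t)^{-(k-r-1)/2}.
\]
The constant $\kappa$ depends only on $g,j,k$. It is finite because \eqref{eq:klingen} converges locally uniformly.

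Let $\Lambda\subset\Z^g$ be the kernel of $C$, a primitive sublattice of rank $r$. Jacobi's identity gives $\det(CT^{-1}C^t)=\det(T|_\Lambda)/\det T$. Inserting this into \eqref{eq:integral}, we obtain
\[
c_T(E_j)\ll\det(T)^{k-(g+1)/2}\sum_{\Lambda}\det(T|_\Lambda)^{-(k-r-1)/2},
\]
where $\Lambda$ runs over the primitive sublattices of rank $r\geq1$.

In a Minkowski reduced basis we have $T\gg\min(T)\,1_g$. The last sum is therefore
\[
\ll\min(T)^{-r(k-r-1)/2}\sum_\Lambda\det(1_g|_\Lambda)^{-(k-r-1)/2}.
\]
For $r=g$ there is a single term. For $r<g$ the series converges, since $k-r-1>g$ and there are $O(R^g)$ primitive sublattices of rank $r$ and covolume at most $R$ \cite{Sch68}. In all cases the exponent of $\min(T)$ is negative. As $\min(T)$ is bounded below on the positive definite indices that occur, the proposition follows.
\qed

\end{document}
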